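\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\bbP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\frp}{\mathfrak p}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfy}{\mathbf y}
\newcommand{\bfF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}

\title[Denominators of rational points on almost all curves]{On the denominators of rational points\\ on almost all curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

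\begin{document}

\begin{abstract}
Over any number field, we consider the complete intersection curves in a given variety that have an equation of degree at least three. For almost all of them, we show that the places in a set $S$ account for at most a fixed proportion, smaller than one, of the height of every rational point. The exceptional set has a power saving, and $S$ may grow with the coefficients. In particular, almost all such curves have no $S$-integral point.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that a random curve over a number field has no $S$-integral point, and not even a rational point that comes close to being $S$-integral. We work with the following families. Let $K$ be a number field of degree $r$ and let $W\subset\bbP^n$ be a geometrically integral variety over $K$ of dimension $q+1\geq 2$. We assume that the scheme $W_\infty=W\cap\{x_0=0\}$ is geometrically integral of dimension $q$. Fix degrees $d_1,\ldots,d_q\geq1$ with $d:=d_1\geq 3$. A tuple $\bfF=(F_1,\ldots,F_q)$ of forms of these degrees in $\calO_K[x_0,\ldots,x_n]$ defines
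\begin{equation}\label{family}
C_\bfF=W\cap\{F_1=\ldots=F_q=0\}.
\end{equation}
For $W=\bbP^2$ this is the family of plane curves of degree $d$. For $W=\bbP^n$ we obtain all systems of $n-1$ equations of the given degrees in $n$ affine unknowns.

To order the curves, we fix an integral basis $\omega_1=1,\omega_2,\ldots,\omega_r$ of $K$. The {\em size} of a vector over $\calO_K$ is the largest absolute value of a coordinate of one of its entries. If $m$ denotes the number of coefficients of $\bfF$, then there are $(2N+1)^{rm}$ tuples of size at most $N$.

For a place $v$, let $|\cdot|_v$ extend one of the standard absolute values of $\Q$ and put $n_v=[K_v:\Q_v]/[K:\Q]$. The letter $S$ always denotes a finite set of places that contains the archimedean ones. For $P=(x_0:\ldots:x_n)\in\bbP^n(K)$ with $x_0\neq0$, we write $\|P\|_v=\max_i|x_i|_v$ and
\begin{equation*}
\lambda_v(P)=\log\frac{\|P\|_v}{|x_0|_v},\qquad h(P)=\sum_v n_v\lambda_v(P),\qquad h_S(P)=\sum_{v\in S}n_v\lambda_v(P).
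\end{equation*}
Thus $h$ is the Weil height, and $P$ is $S$-integral precisely when $h_S(P)=h(P)$.

Put $k=d(d+1)/2$. Let $w_1\leq\ldots\leq w_k$ be the $k$ smallest values of $\alpha+d\beta$ for $(\alpha,\beta)\in\Z_{\geq0}^2$, listed with multiplicity, and set
\begin{equation}\label{defkappa}
\overline w=\frac{w_1+\ldots+w_k}{k},\qquad \kappa_d=\frac{d-1}{\overline w}.
\end{equation}
For example, $\kappa_3=12/13$, $\kappa_4=5/6$ and $\kappa_5=3/4$. We denote by $R_{S,\eps}(N)$ the number of $\bfF$ of size at most $N$ for which some $P\in C_\bfF(K)$ satisfies either $x_0=0$ or
\begin{equation}\label{close}
h_S(P)\geq(\kappa_d+\eps)h(P).
\end{equation}

\begin{theo}\label{theo1}
For every $\eps>0$ there is some $\delta>0$ such that
\begin{equation*}
R_{S,\eps}(N)\ll N^{rm-\delta}
\end{equation*}
whenever $N\geq 2$ and $S$ has at most $\delta\log N$ finite places. Neither $\delta$ nor the implied constant depends on $S$. One has $\kappa_d<1$ for all $d\geq3$, and $\kappa_d\leq(\frac32+o(1))d^{-1/2}$ as $d\to\infty$.
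\end{theo}

There is no restriction on the height of $P$ here. On a single curve of positive genus, the theorems of Siegel and Mahler show that (\ref{close}) has finitely many solutions. Theorem \ref{theo1} says that it usually has none.

Let $R_S(N)$ count the $\bfF$ of size at most $N$ for which $C_\bfF$ has an $S$-integral point. The choice $\eps=1-\kappa_d$ gives our second result.

\begin{theo}\label{theo2}
There is some $\delta>0$ such that $R_S(N)\ll N^{rm-\delta}$ whenever $S$ has at most $\delta\log N$ finite places. In particular, for every number field $K$ and every fixed $S$, almost all curves in the family (\ref{family}) have no $S$-integral point.
\end{theo}

Since $S$ may grow with $N$, we also learn something about the prime factors of arbitrary rational solutions.

\begin{cor}\label{cor1}
Let $d\geq3$ and $0<\eps<1-\kappa_d$. There is some $\delta>0$ such that the following holds for all but a proportion $O(N^{-\delta})$ of the forms $F\in\Z[x_0,x_1,x_2]$ of degree $d$ and size at most $N$. In every primitive integer zero of $F$, each coordinate is non-zero, and its part composed of primes greater than $\delta\log N\log\log N$ exceeds
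\begin{equation*}
\max\{|x_0|,|x_1|,|x_2|\}^{1-\kappa_d-\eps}.
\end{equation*}
\end{cor}

The scarcity of $S$-integral points is not caused by local obstructions. Let $R_S^\loc(N)$ be the number of $\bfF$ of size at most $N$ for which the affine part $x_0=1$ of $C_\bfF$ has a point over $K_v$ for every $v\in S$ and over $\calO_v$ for every $v\notin S$.

\begin{prop}\label{prop1}
Let $W=\bbP^2$ and let $S$ be fixed. Then
\begin{equation*}
R_S^\loc(N)=(c_\loc+o(1))N^{rm},
\end{equation*}
where $c_\loc>0$ is the product of local densities given in (\ref{cloc}).
\end{prop}

Together with Theorem \ref{theo2}, this shows that $(c_\loc+o(1))N^{rm}$ of the plane curves of degree $d$ violate the Hasse principle for $S$-integral points. These are almost all of the locally soluble ones.

\begin{rem}
Poonen and Voloch \cite{PV} conjectured that almost all plane curves of degree at least four over $\Q$ have no rational point. Theorem \ref{theo2} settles the $S$-integral analogue over every number field. We do not prove the conjecture itself, as rational points with $h_S(P)<(\kappa_d+\eps)h(P)$ remain possible. For $d=3$, Bhargava \cite{Bh1} has shown that a positive proportion of the curves do have rational points.
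\end{rem}

Several other families have been examined from this point of view. Bhargava \cite{Bh2} proved that most hyperelliptic curves of large genus have no rational point. Akhtari and Bhargava \cite{AB} showed that a positive proportion of the Thue equations $F(x,y)=h$ over $\Z$ fail the integral Hasse principle, and they record the expectation that almost all locally soluble ones do. Faye \cite{Fa} obtained a positive proportion over $\Q$ and over imaginary quadratic fields of class number one with the help of the quantitative Subspace Theorem, and proportion one on average over $h$. Diagonal equations were treated by Dietmann and Marmon \cite{DM} under the $abc$ conjecture. For elliptic curves, Alp\"oge and Ho \cite{AH} bound the second moment of the number of integral points, while Chan \cite{Ch} and Browning and Chan \cite{BC} study their absence in families of twists.

Our proof varies only the coefficient $t$ of $x_0^d$ in $F_1$. The curves of this pencil agree to order $d$ at infinity, so one application of the Subspace Theorem serves all of them. Applying that theorem to forms which vanish to high order at infinity is an idea of Corvaja and Zannier \cite{CZ1,CZ2}, and the count of vanishing orders is familiar from the determinant method of Bombieri and Pila \cite{BP}. The quantitative version of Evertse and Ferretti \cite{EF} places all large solutions of (\ref{close}), for all $t$, on a few curves of degree less than $d$. We have no control over the coefficients of these curves. On each of them, however, $t$ has fewer than $d$ poles, all of order divisible by $d$. This remains true modulo suitable primes and forces $t$ to miss many residue classes. The large sieve then applies, much as for thin sets in \cite[Chapter 13]{Se}.

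Proposition \ref{prop1} is proved in section \ref{local}. Section \ref{infinity} constructs the auxiliary forms, and section \ref{curves} produces the curves of small degree. We reduce these curves modulo primes in section \ref{inert}. The last section combines the estimates.

Throughout, constants may depend on $K$, the integral basis, $W$, the degrees and $\eps$. Outside section \ref{local} they never depend on $S$.

\section{Local solubility}\label{local}

Here we prove Proposition \ref{prop1}, along the lines of \cite{PV}. Let $\Omega_v$ be the set of ternary forms of degree $d$ that satisfy the local condition at $v$. We take the coefficients in $K_v$ if $v$ is archimedean and in $\calO_v$ otherwise.

A smooth plane curve with a $K_v$-point has one with $x_0\neq0$. Moreover, $\bbP^2(K_v)$ and $\calO_v^2$ are compact. By the implicit function theorem, membership in $\Omega_v$ is therefore locally constant where the discriminant does not vanish. So the boundary of $\Omega_v$ has measure zero. Also $\Omega_v$ has positive measure, since it contains a neighbourhood of any smooth curve through $(1:0:0)$.

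The geometrically reducible forms make up a closed subset of codimension $d-1\geq2$. If $\frp$ has large norm and $F$ modulo $\frp$ lies outside this subset, then Weil's bound provides a smooth affine point modulo $\frp$, and $F\in\Omega_\frp$ by Hensel's lemma. In particular, the measure $\mu_\frp$ of $\Omega_\frp$ is $1+O({\rm N}\frp^{-2})$.

We identify $\calO_K^m$ with $\Z^{rm}$. For a large rational prime $p$, insolubility at some $\frp\mid p$ then forces the coefficient vector modulo $p$ into a fixed subscheme of codimension at least two. Hence Ekedahl's sieve, in the form of \cite[Lemmas 20 and 21]{PS}, shows that the density of the everywhere locally soluble forms is the product of the local densities. This is Proposition \ref{prop1} with
\begin{equation}\label{cloc}
c_\loc=\mu_\infty\prod_\frp\mu_\frp>0,
\end{equation}
where $\mu_\infty$ is the volume of the part of $[-1,1]^{rm}$ on which all archimedean conditions hold.

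\section{Evaluation of forms near infinity}\label{infinity}

We write $F_1=G+tx_0^d$, where $G$ has no term in $x_0^d$. The coefficients of $G,F_2,\ldots,F_q$ are collected in a vector $\bfa$ with $m-1$ entries. We write $C_{\bfa,t}$ for $C_\bfF$ and put
\begin{equation*}
X_\bfa=W\cap\{F_2=\ldots=F_q=0\},\qquad Z_\bfa=X_\bfa\cap\{x_0=G=0\}.
\end{equation*}
For generic $\bfa$, Bertini's theorem shows that $Z_\bfa$ is a transversal intersection in the smooth locus of $W_\infty$. It consists of
\begin{equation*}
\Delta=d_1\cdots d_q\deg W\geq d
\end{equation*}
points. These are the points at infinity of $C_{\bfa,t}$, whatever the value of $t$.

We first work with the generic pencil. Treat the entries of $\bfa$ as indeterminates, let $a_0$ be one of them, and put $\bfb=\bfa/a_0$. Let $\Lambda$ be an algebraic closure of $K(\bfb)$ and set $\widetilde G=G/a_0$. We let $I\subset\Lambda[x_0,\ldots,x_n]$ be the ideal generated by $F_2/a_0,\ldots,F_q/a_0$ and by fixed generators, with coefficients in $\calO_K$, of the ideal of $W$. For $j\geq0$ we put
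\begin{equation*}
I_j=I+(x_0^\alpha\widetilde G^\beta:\ \alpha+d\beta\geq j).
\end{equation*}
Let $X$ and $Z$ be the schemes over $\Lambda$ defined by $I$ and $I_1$. The letter $U$ will denote a $k$-tuple of distinct monomials of degree $d-1$. A basis of the span of $U$ is called {\em unimodular} if it has determinant $1$ with respect to $U$.

\begin{lem}\label{generic}
For every $z\in Z$ there is a form $E_z$ over $\Lambda$, and for every $z$ and $U$ there is a unimodular basis $L_{z,1},\ldots,L_{z,k}$ of the $\Lambda$-span of $U$, such that
\begin{equation}\label{id1}
E_zL_{z,i}\in I_{w_i}\qquad(1\leq i\leq k).
\end{equation}
They can be chosen so that, for some integer $\rho\geq1$,
\begin{equation}\label{id2}
x_j^\rho\in I_1+(E_z:\ z\in Z)\qquad(0\leq j\leq n).
\end{equation}
\end{lem}

\begin{proof}
Let $y$ be a coordinate that does not vanish at $z$. By transversality, $X$ is a smooth surface at $z$ with local parameters $x_0/y$ and $\widetilde G/y^d$. Hence the ideal defined by $I_j$ in the local ring of $X$ at $z$ has colength
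\begin{equation}\label{defnu}
\nu(j)=\sharp\{(\alpha,\beta)\in\Z_{\geq0}^2:\ \alpha+d\beta<j\}.
\end{equation}
We have $\nu(w_i)\leq i-1$. So the forms in the span of $U$ that lie in $I_{w_i}$ locally at $z$ make up a space of dimension at least $k-i+1$. From these spaces we choose linearly independent elements $L_{z,k},L_{z,k-1},\ldots,L_{z,1}$, in this order, and we scale one of them to make the determinant $1$.

Clearing local denominators gives a form $E_z$ with $E_z(z)\neq0$ for which (\ref{id1}) holds for all $i$ and all $U$. The ideal in (\ref{id2}) has no projective zero, so the last claim follows from the Nullstellensatz.
\end{proof}

We write (\ref{id1}) and (\ref{id2}) as explicit identities between forms, once and for all. They involve finitely many coefficients in $\Lambda$. Thus there is a non-zero $D_0\in\calO_K[\bfb]$ such that all these coefficients are integral over
\begin{equation*}
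A=\calO_K[\bfb,1/D_0].
\end{equation*}
Choose $e>\deg D_0$ and put $D(\bfa)=a_0^eD_0(\bfa/a_0)$. This is a form of degree $e$ over $\calO_K$, and it is divisible by $a_0$.

From now on, $\bfa\in\calO_K^{m-1}$ is a vector of size at most $N$. Suppose that $D(\bfa)\neq0$. The homomorphism $A\to K$ given by $\bfa$ extends, with values in $\overline K$, to the finite $A$-algebra generated by the above coefficients. We fix one extension. It turns our identities into identities over a number field $K'\supset K$ of degree $O(1)$.

For a place $v$ of $K$ or $K'$, we define
\begin{equation*}
M_v=\begin{cases}|D(\bfa)|_v^{-1}&\text{if $v$ is finite,}\\ c_1N^e|D(\bfa)|_v^{-1}&\text{if $v$ is archimedean.}\end{cases}
\end{equation*}
In the first case $M_v\geq1$. The constant $c_1\geq1$ is chosen so large that $M_v\geq2$ in the second case. The product formula gives
\begin{equation}\label{prodM}
\prod_vM_v^{n_v}=c_1N^e.
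\end{equation}
The quantity
\begin{equation*}
\xi_S(\bfa)=\sum_{v\in S}n_v\log M_v
\end{equation*}
measures how close the pencil is to being degenerate at the places of $S$. Like $h$ and $h_S$, it does not change if we replace $K$ by $K'$ and $S$ by the set $S'$ of places above it.

\begin{lem}\label{evaluation}
There is a constant $c\geq1$ with the following property. Let $D(\bfa)\neq0$. For each $U$ there is a list of $O(1)$ unimodular bases of the $K'$-span of $U$, which includes $U$ itself, such that the following holds at every place $v$ of $K'$.

a) All coefficients of these bases have absolute value at most $M_v^c$.

b) Let $t\in\calO_K$ have size at most $N$, and let $P\in C_{\bfa,t}(K)$ have $x_0\neq0$. Then some basis $L_1,\ldots,L_k$ in the list satisfies
\begin{equation}\label{small}
|L_i(P)|_v\leq M_v^c\exp(-w_i\lambda_v(P))\,\|P\|_v^{d-1}\qquad(1\leq i\leq k).
\end{equation}
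\end{lem}

The essential point is that the list does not depend on $t$.

\begin{proof}
The list consists of $U$ and the specialised bases $(L_{z,i})_i$ for $z\in Z$. We write $x\preceq y$ if $x\leq M_v^{O(1)}y$. Constants coming from the triangle inequality or from fixed elements of $\calO_K$ occur only at archimedean places, and there they are absorbed because $M_v\geq2$.

Put $N_v=N$ if $v$ is archimedean and $N_v=1$ otherwise. As $D/a_0$ is a form of degree $e-1$ over $\calO_K$, we have
\begin{equation*}
N_v^e\preceq|D(\bfa)|_v\preceq|a_0|_vN_v^{e-1},
\end{equation*}
so that $N_v\preceq|a_0|_v$. Hence the entries of $\bfb$, as well as $t/a_0$ and $1/D_0(\bfb)=a_0^e/D(\bfa)$, have absolute value $\preceq1$. The same then holds for any fixed element of $A$, and for any fixed element integral over $A$. This proves a), and it bounds all coefficients in the identities (\ref{id1}) and (\ref{id2}).

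For b), we scale $P$ so that $\|P\|_v=1$ and put $u=|x_0|_v=\exp(-\lambda_v(P))$. The generators of $I$ vanish at $P$, and
\begin{equation*}
|\widetilde G(P)|_v=|t/a_0|_v\,u^d\preceq u^d.
\end{equation*}
We evaluate (\ref{id2}) at $P$ for an index $j$ with $|x_j|_v=1$. This shows that $1\preceq u$ or that $1\preceq|E_z(P)|_v$ for some $z$. In the first case, the basis $U$ satisfies (\ref{small}). In the second case, (\ref{id1}) yields
\begin{equation*}
|L_{z,i}(P)|_v\preceq|E_z(P)L_{z,i}(P)|_v\preceq u^{w_i},
\end{equation*}
as required.
\end{proof}

\section{Curves of small degree}\label{curves}

We begin by stating the results of Evertse and Ferretti that we need. For each place $v$ of a number field $K'$, let $L_1^{(v)},\ldots,L_k^{(v)}$ be linear forms in $k$ variables over $K'$ with determinant $1$. Suppose that the set $\mathcal L$ of all these forms has at most $R$ elements. Let $c_{iv}$ be real numbers, zero for almost all $v$, with
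\begin{equation}\label{normal}
\sum_{i=1}^kc_{iv}=0\quad\text{for all }v,\qquad\sum_v\max_ic_{iv}\leq1.
\end{equation}
For $Q\geq1$ and $\bfy\in K'^k$, put
\begin{equation*}
H_Q(\bfy)=\prod_v\max_i|L_i^{(v)}(\bfy)|_v^{n_v}Q^{-c_{iv}},\qquad
H_{\mathcal L}=\prod_v\max_{L_i\in\mathcal L}|\det(L_1,\ldots,L_k)|_v^{n_v}.
\end{equation*}

\begin{theo}[{\cite[Theorem 2.1 and Proposition 4.2]{EF}}]\label{EF}
Let $0<\theta\leq1$, and let $\Sigma(Q)$ be the set of $\bfy\in K'^k$ with $H_Q(\bfy)\leq Q^{-\theta}$.

a) There are proper subspaces of $K'^k$, their number bounded in terms of $k$, $\theta$ and $R$ alone, such that each $\Sigma(Q)$ with $Q\geq\max\{H_{\mathcal L}^{1/R},k^{1/\theta}\}$ lies in one of them.

b) If $Q_0\geq k^{1/\theta}$, then all $\Sigma(Q)$ with $Q_0\leq Q<Q_0^{1+\theta/2}$ lie in a single proper subspace.
\end{theo}

We may assume that $\eps\leq1$, and we set $\eta=1/(2r(n+1))$. Let $\calP_\bfa$ be the set of points $P$ with $x_0\neq0$ that lie in $C_{\bfa,t}(K)$ for some $t$ of size at most $N$, and that satisfy both (\ref{close}) and $h(P)\geq\eta\log N$.

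\begin{prop}\label{cover}
There are constants $0<\gamma\leq1$ and $c_2\geq2$ with the following property. Let $N$ be sufficiently large, and assume that $D(\bfa)\neq0$ and $\xi_S(\bfa)\leq\gamma\log N$. Then $\calP_\bfa$ is contained in a union of at most $c_2^{\sharp S}$ points and geometrically integral curves $\Gamma\subset X_\bfa$ over $K$ of degree at most $d-1$.
\end{prop}

\begin{proof}
We take $\gamma=\eps\eta/(4c)$, with $c$ as in Lemma \ref{evaluation}.

{\em First step:} We sort the points into types. Fix $U$, and put $s=\sharp S'\ll\sharp S$ and $J=\lceil2s/\eps\rceil$. For $P\in\calP_\bfa$ and $v\in S'$, let
\begin{equation*}
j_v=\lfloor Jn_v\lambda_v(P)/h(P)\rfloor\geq0.
\end{equation*}
From (\ref{close}) and $h_S\leq h$ we get
\begin{equation}\label{sumj}
\kappa_d+\frac\eps2\leq\frac1J\sum_{v\in S'}j_v\leq1.
\end{equation}
The {\em type} of $P$ consists of the vector $(j_v)$ together with a choice, for each $v\in S'$, of a basis from the list for which (\ref{small}) holds. By (\ref{sumj}) there are at most $\binom{J+s}{s}\leq2^{J+s}$ vectors $(j_v)$. Hence there are $O(1)^{\sharp S}$ types.

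{\em Second step:} We show that, for the points of one type, the vectors $U(P)\in K^k$ lie in $O(1)$ proper subspaces. For $v\in S'$, let the $L_i^{(v)}$ be the chosen basis, regarded as linear forms in the monomials of $U$, and put
\begin{equation*}
c_{iv}=\Big(1-\frac{w_i}{\overline w}\Big)\frac{j_v}{J}.
\end{equation*}
For $v\notin S'$ we take the coordinate forms and $c_{iv}=0$. Since $w_1=0$, condition (\ref{normal}) follows from (\ref{defkappa}) and (\ref{sumj}).

Given $P$, set $Q=\exp(\overline wh(P))$. Then $Q\geq N^\eta$, as $\overline w\geq1$. For $v\in S'$ we have $n_v\lambda_v(P)\geq j_vh(P)/J$, so (\ref{small}) gives
\begin{equation*}
|L_i^{(v)}(U(P))|_v^{n_v}Q^{-c_{iv}}\leq M_v^{cn_v}\|P\|_v^{(d-1)n_v}Q^{-j_v/J}.
\end{equation*}
At any other place, the left-hand side is at most $\|P\|_v^{(d-1)n_v}$. We multiply over all $v$ and use $\exp((d-1)h(P))=Q^{\kappa_d}$ together with (\ref{sumj}). The result is
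\begin{equation*}
H_Q(U(P))\leq\exp(c\,\xi_S(\bfa))\,Q^{-\eps/2}\leq N^{\eps\eta/4}Q^{-\eps/2}\leq Q^{-\eps/4}.
\end{equation*}

Now we apply Theorem \ref{EF} with $\theta=\eps/4$ and $R=O(1)$. Lemma \ref{evaluation}.a) and (\ref{prodM}) show that $H_{\mathcal L}\leq N^{c_3}$ for a constant $c_3\geq1$. Part a) of the theorem deals with all $Q\geq N^{c_3}$. The range $N^\eta\leq Q<N^{c_3}$ is covered by $O(1)$ of the intervals in part b). This proves the claim of this step.

{\em Third step:} There are $O(1)$ tuples $U$. Taking a common refinement, we split $\calP_\bfa$ into $O(1)^{\sharp S}$ classes, on each of which any $k$ monomials of degree $d-1$ are linearly dependent. The forms of degree $d-1$ that vanish on a given class therefore have codimension less than $k$. Let $B\subset\bbP^n_{\overline K}$ be their common zero set. By B\'ezout's theorem, it has $O(1)$ irreducible components.

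An irreducible curve of degree at least $d$ projects birationally onto a plane curve of the same degree. No non-zero ternary form of degree $d-1$ vanishes on the latter, and the space of these forms has dimension $k$. Thus such a curve imposes at least $k$ conditions on the forms of degree $d-1$ and cannot lie in $B$. A variety of dimension at least two contains irreducible curves of arbitrarily large degree. So every component of $B$ is a point or a curve of degree at most $d-1$.

A curve that is not defined over $K$ has its $K$-points in its intersection with a conjugate, and so has $O(1)$ of them. A curve that is not contained in $X_\bfa$ meets $X_\bfa$ in $O(1)$ points. We replace such curves by the points in question.
\end{proof}

\section{Reduction at inert primes}\label{inert}

Put $T=(d^2)!$. Above each rational prime $p\equiv1\bmod T$ that splits completely in $K$, we fix a prime $\frp$ of $K$. Its residue field is $\F_p$. We reduce $W$ by taking its closure in $\bbP^n_{\calO_K}$, and we reduce $Z_\bfa$ by intersecting with the reductions of $x_0,G,F_2,\ldots,F_q$.

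\begin{defi}
Such a prime $p$ is {\em inert} for $\bfa$ if the reduction of $Z_\bfa$ modulo $\frp$ has exactly $\Delta$ geometric points and Frobenius permutes them transitively.
\end{defi}

\begin{lem}\label{manyinert}
For all but a proportion $O(N^{-1/4}\log N)$ of the $\bfa$ of size at most $N$, there are $\gg N^{1/4}/\log N$ inert primes $p\leq N^{1/4}$.
\end{lem}

\begin{proof}
The schemes $Z_\bfa$ form a generically \'etale cover of degree $\Delta$ of the space of all $\bfa$. For generic $F_2,\ldots,F_q$, the curve $W_\infty\cap\{F_2=\ldots=F_q=0\}$ is geometrically integral by Bertini's theorem. In the Veronese embedding of degree $d$, the $Z_\bfa$ are its hyperplane sections. The monodromy group of the hyperplane sections of an integral curve in characteristic zero is the full symmetric group \cite[Chapter III, \S1]{ACGH}. Hence our cover has geometric monodromy group $S_\Delta$, and so has its reduction modulo any large $\frp$. We apply the Lang--Weil estimate to the twist of the Galois closure by a $\Delta$-cycle. It shows that, for large $p$, the proportion $\rho_p$ of the $\bfa$ modulo $\frp$ for which $p$ is inert is at least $1/(2\Delta)$.

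Put $V=\sum_{p\leq N^{1/4}}\rho_p$. The primes under consideration have positive density, so $V\gg N^{1/4}/\log N$. Among the $\bfa$ of size at most $N$, the prime $p$ is inert for a proportion $\rho_p+O(p/N)$. Two distinct primes $p,p'$ are both inert for a proportion $\rho_p\rho_{p'}+O(pp'/N)$. Therefore the number of inert primes $p\leq N^{1/4}$ has mean $V+O(1)$ and variance $O(V)$. Chebyshev's inequality completes the proof.
\end{proof}

The next lemma makes no assumption on the coefficients of $\Gamma$ or on the shape of its reduction.

\begin{lem}\label{values}
Let $\Gamma\subset X_\bfa$ be a geometrically integral curve over $K$ of degree at most $d-1$, and let $p$ be inert for $\bfa$. Then the $t\in\calO_K$ with $\Gamma(K)\cap C_{\bfa,t}(K)\neq\emptyset$ miss at least $p/T-O(p^{1/2})$ residue classes modulo $\frp$.
\end{lem}

\begin{proof}
Let $\overline\Gamma$ be the fibre at $\frp$ of the closure of $\Gamma$. By flatness, it has pure dimension one and degree at most $d-1$. The equations of $X_\bfa$ vanish on it. As $p$ is inert and $\Delta\geq d$, the forms $x_0$ and $G$ have no common zero on $\overline\Gamma$ of degree less than $d$ over $\F_p$. In particular, a point of $\Gamma(K)\cap C_{\bfa,t}(K)$ reduces to an $\F_p$-point with $x_0\neq0$. There the function
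\begin{equation*}
\varphi=-G/x_0^d
\end{equation*}
takes the value $t$ modulo $\frp$.

Take the reduced union of those components of $\overline\Gamma$ that do not lie in $\{x_0=0\}$, and let $Y$ be its normalisation. This is a smooth projective curve over $\F_p$, which need not be connected and which we may assume to be non-empty. The union has $O(1)$ singular points. It is thus enough to show that $\varphi(Y(\F_p))$ misses at least $p/T-O(p^{1/2})$ elements of $\F_p$.

At most $d-1$ geometric points of $Y$ lie over $\{x_0=0\}$, and each geometric component of $Y$ contains one. Frobenius permutes these points, so they have degree less than $d$, and $G$ vanishes at none of them. They are therefore exactly the poles of $\varphi$, and each has order divisible by $d$. It follows that $\varphi\colon Y\to\bbP^1$ is finite of degree at most $d(d-1)$. Since $p>T$, it is separable.

Let $\calG$ be the Galois group of the Galois closure of $\varphi$, viewed as a permutation group on the geometric generic fibre. Its order divides $T$, so all ramification is tame. Choose a place of the Galois closure above $\infty$. Let $\tau$ generate its inertia group, and let $\sigma$ be a Frobenius element of its decomposition group. The cycles of $\tau$ correspond to the geometric poles of $\varphi$, and their lengths are the pole orders. Thus $\tau$ has at most $d-1$ cycles, each of length divisible by $d$.

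As $p\equiv1\bmod T$, we have $\sigma\tau\sigma^{-1}=\tau^p=\tau$. Hence $\sigma$ permutes the cycles of $\tau$. If $\sigma$ moves a cycle, then no $\sigma\tau^j$ has a fixed point in it. If $\sigma$ preserves a cycle, then it acts there as a power of $\tau$. In that case, the $j$ for which $\sigma\tau^j$ has a fixed point in the cycle lie in a single class modulo $d$. There are fewer than $d$ cycles, so some $\sigma\tau^j$ has no fixed point at all.

This element induces the Frobenius on the constant field of the Galois closure, because $\infty$ is a place of degree one. The genus of the Galois closure is $O(1)$ by the Riemann--Hurwitz formula. By the Chebotarev theorem for function fields \cite[Proposition 6.4.8]{FJ}, at least $p/\sharp\calG-O(p^{1/2})$ elements of $\F_p$ are unramified and have Frobenius conjugate to $\sigma\tau^j$. No point of $Y(\F_p)$ lies above any of them.
\end{proof}

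\section{Proof of the main theorem}

We first check that the hypothesis of Proposition \ref{cover} is usually satisfied.

\begin{lem}\label{typical}
There is some $\delta_1>0$ with the following property. If $S$ has at most $\delta_1\log N$ finite places, then all but a proportion $O(N^{-\delta_1})$ of the $\bfa$ of size at most $N$ satisfy $D(\bfa)\neq0$ and $\xi_S(\bfa)\leq\gamma\log N$.
\end{lem}

\begin{proof}
The norm $\calD(\bfa)={\rm N}_{K/\Q}D(\bfa)$ is a non-zero form of degree $g=re$, with integer coefficients, in the $r(m-1)$ coordinates of $\bfa$. Let $S_0$ be the set of rational primes below $S$ and put $s=\sharp S_0$. If $\calD(\bfa)\neq0$, let $l(\bfa)$ be its largest divisor composed of primes in $S_0$. Then
\begin{equation*}
\xi_S(\bfa)\leq\log c_1+\frac1r\log\frac{N^g}{|\calD(\bfa)|}+\frac1r\log l(\bfa).
\end{equation*}
For large $N$, it thus suffices to have $|\calD(\bfa)|\geq N^{g-\gamma/3}$ and $l(\bfa)\leq N^{\gamma/3}$.

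Fix an integral vector $\bfa^*$ with $c_4=\calD(\bfa^*)\neq0$. The vectors of size at most $N$ are covered by $O(N^{r(m-1)-1})$ progressions $\bfa+u\bfa^*$ with $u\in\Z$ and $u\ll N$. On each of them, $\calD$ is a polynomial $c_4\prod_{i=1}^g(u-\alpha_i)$. If its absolute value is less than $N^{g-\gamma/3}$, then $u$ lies within $N^{1-\gamma/(3g)}$ of a complex root. This leaves $O(N^{1-\gamma/(3g)})$ values of $u$.

If $p^j$ divides the value of the polynomial, then $|u-\alpha_i|_p^g\leq p^{-j}/|c_4|_p$ for some $p$-adic root $\alpha_i$. So, for $l$ composed of primes in $S_0$, the $u$ for which $l$ divides the value lie in at most $g^s$ residue classes, each of modulus at least $(l/|c_4|)^{1/g}$. For $l>N^{\gamma/3}$ there are $O(g^sN^{1-\gamma/(3g)})$ such $u$.

Only $l\ll N^g$ can occur. The number of these $l$ is at most $\binom{s+L}{s}$ with $L=O(\log N)$. For any $y>0$ we have $\binom{s+L}{s}\leq y^{-s}(1+y)^{s+L}$. Choosing first $y$ and then $\delta_1\leq\gamma/(6g)$ small enough, we obtain $g^s\binom{s+L}{s}\ll N^{\gamma/(6g)}$. Hence each progression contains $O(N^{1-\gamma/(6g)})$ exceptional vectors.
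\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Put $\delta=\min\{\delta_1,\,1/9,\,1/(8\log c_2)\}$. We may assume that $N$ is large. The vectors $\bfa$ that are exceptional in Lemma \ref{manyinert} or Lemma \ref{typical} contribute $O(N^{rm-\delta})$ to $R_{S,\eps}(N)$. Fix any other $\bfa$. We bound the number of $t$ of size at most $N$ for which $C_{\bfa,t}$ is counted.

No $C_{\bfa,t}$ has a $K$-point with $x_0=0$. Indeed, such a point would lie on $Z_\bfa$, whose reduction at an inert prime has no $\F_p$-point. A point with $x_0\neq0$ lies on $C_{\bfa,t}$ for at most one $t$. By Schanuel's theorem \cite[\S2.5]{Se}, there are $O(N^{r(n+1)\eta})=O(N^{1/2})$ points in $\bbP^n(K)$ with $h(P)<\eta\log N$. These account for $O(N^{1/2})$ values of $t$.

The remaining solutions of (\ref{close}) belong to $\calP_\bfa$, so they are covered by the points and curves of Proposition \ref{cover}. Each point accounts for at most one $t$. Let $\Gamma$ be one of the curves. Write $t=t_1+t_2\omega_2+\ldots+t_r\omega_r$ and fix $t_2,\ldots,t_r$. By Lemma \ref{values}, the integers $t_1\in[-N,N]$ that arise from $\Gamma(K)$ miss $\omega(p)\geq p/(2T)$ classes modulo each sufficiently large inert prime $p$. The large sieve \cite[Chapter 12]{Se} and Lemma \ref{manyinert} bound their number by
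\begin{equation*}
\ll N\Big(\sum_{\substack{p\leq N^{1/4}\\ p\text{ inert}}}\frac{\omega(p)}{p}\Big)^{-1}\ll N^{3/4}\log N.
\end{equation*}
Since $c_2^{\sharp S}\ll N^{1/8}$, the total number of $t$ is
\begin{equation*}
\ll N^{1/2}+c_2^{\sharp S}N^{r-1/4}\log N\ll N^{r-1/9}.
\end{equation*}
Summing over $\bfa$ gives the bound for $R_{S,\eps}(N)$. The assertions about $\kappa_d$ are the content of Lemma \ref{kappa} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take $K=\Q$ and $W=\bbP^2$. Let $S$ consist of $\infty$ and the primes up to $\delta\log N\log\log N$. By Chebyshev's bound there are $O(\delta\log N)$ such primes when $N$ is large, so Theorem \ref{theo1} applies if $\delta$ is small enough. For a primitive integer point, $h(P)-h_S(P)$ is the logarithm of the part of $x_0$ composed of primes outside $S$. This proves the claim for $x_0$, and permuting the variables proves it for $x_1$ and $x_2$.
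\end{proof}

It remains to estimate the exponent.

\begin{lem}\label{kappa}
One has $\kappa_d<1$ for all $d\geq3$, and $\kappa_d\leq(\frac32+o(1))d^{-1/2}$.
\end{lem}

\begin{proof}
For $d=3$ the weights are $0,1,2,3,3,4$, so $\kappa_3=12/13$. For $d=4$ they are $0,1,2,3,4,4,5,5,6,6$, so $\kappa_4=5/6$.

In general, let $L=\lceil j/d\rceil$. The function in (\ref{defnu}) satisfies
\begin{equation*}
\nu(j)=\sum_{\beta=0}^{L-1}(j-d\beta)=L\Big(j+\frac d2\Big)-\frac{dL^2}{2}\leq\frac{(j+d/2)^2}{2d}.
\end{equation*}
Since $\nu(w_i+1)\geq i$, it follows that $w_i\geq\sqrt{2di}-d/2-1$. Using $\sum_{i\leq k}\sqrt i\geq\frac23k^{3/2}$, we find
\begin{equation*}
\overline w\geq\frac23d\sqrt{d+1}-\frac d2-1.
\end{equation*}
For $d\geq5$ we have $\frac23\sqrt{d+1}>\frac32$, and hence $\overline w>d-1$. The same inequality gives the asymptotic bound.
\end{proof}

\end{document}
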